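\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\cal N}}
\def\F{{\cal F}}

\begin{document}
\title{{\Large Spherical averages for well-distributed sets\\ beyond the decoupling exponent}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study spherical averages of Fourier transforms of thickened well-distributed sets in $\R^d$. Iosevich and Rudnev conjectured that at the critical dimension $d/2$ they decay essentially like $t^{-d/2}$. The best known bound, which comes from refined decoupling, misses this exponent by $1/(d+1)$. We improve that bound by a power in every dimension $d\geq2$, and reduce the deficit to $O(d^{-2})$. For Meyer sets in dimensions $d\geq53$ we prove the conjectured bound with no loss. In the plane we show that the conjecture is false.
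\end{abstract}

\section{Introduction}

The distance problems of Erd\H os and Falconer ask how many distances a large set must determine. Mattila \cite{Ma} connected the continuous problem with the decay of $L^2$ spherical averages of Fourier transforms. Iosevich and Rudnev \cite{IR} examined these averages for measures obtained by thickening a well-distributed set. They proved an upper bound, and conjectured that at the critical dimension no such set behaves essentially worse than the integer lattice.

Their upper bound, which in the plane matches that of Wolff \cite{Wo}, was extended to general Frostman measures by Du and Zhang \cite{DZ}. For well-distributed sets a stronger bound follows from the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite{GIOW}, in the weighted form of Carbery, Iliopoulou and Wang \cite{CIW}. A proof of Falconer's conjecture has recently been released (\cite{OA}, see also \cite{ILLLR}), but that theorem does not determine the size of an individual spherical average.

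The inequality of \cite{CIW} is essentially sharp among $C^2$ hypersurfaces (Cairo and Zhang \cite{CZ}), so one expects further progress to require more of the sphere than its curvature. We use two such features. The distance $|x-y|$ is an analytic function of infinite rank, and this gives a power saving in every dimension. Its square is a quadratic form, and this, with some additive combinatorics, gives a much larger saving in high dimensions. In the other direction, the number fields behind the recent disproof of the unit distance conjecture give a planar counterexample.

\subsubsection*{Spherical averages and statement of results}

Let $d\geq2$. A set $A\subset\R^d$ is {\em well-distributed} if its points are $c_A$-separated and every cube of side $C_A$ meets it. It is a {\em Meyer set} if, in addition, $A-A$ is separated. Lattices and the usual cut-and-project quasicrystals are Meyer sets.

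Let $A_q=A\cap B(0,q)$ with $q$ large, let $0<s<d$, and put $p=d/s$. Fix a radial test function $\phi\geq0$ with $\int\phi=1$. Following \cite{IR}, set
$$
d\mu_s(x)=\frac1{\#A_q}\sum_{a\in A_q}q^{pd}\phi\big(q^p(x-a/q)\big)\,dx,\qquad
\sigma_{\mu_s}(t)=\int_{S^{d-1}}|\widehat{\mu_s}(t\omega)|^2d\omega .
$$
We write $e(u)=e^{2\pi iu}$, and $\|\cdot\|$ is the $\ell^2$ norm of a vector or the operator norm of a matrix. Implicit constants may depend on $d$, $s$, $\phi$ and the constants attached to $A$, but not on $q$ or $t$. An {\em absolute} constant is independent of all of these.

All the upper bounds we discuss have the form
\begin{equation}\label{main}
\sigma_{\mu_s}(t)\lesssim\Big(q^{-d}+q^{1-d}\Big(\frac qt\Big)^{1-\kappa}\Big)\,\eta\Big(\frac t{q^p}\Big),\qquad t\geq q,
\end{equation}
where $\eta$ decreases faster than any power. For $s=d/2$ this gives $\sigma_{\mu_{d/2}}(t)\lesssim t^{-d/2+\kappa/2}$.

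The bound of \cite[Theorem 1.1]{IR} is (\ref{main}) with $\kappa=1$. The inequality of \cite{CIW}, applied to the unit neighbourhood of $(t/q)A_q$, gives every $\kappa>2/(d+1)$ in the range $t\leq q^2$. To our knowledge this was the best bound available. The lattice shows that $\kappa\geq0$ is necessary, and the conjecture \cite[Question 3.2]{IR} is that $\sigma_{\mu_{d/2}}(t)\lesssim_\epsilon t^{-d/2+\epsilon}$.

\begin{theorem}\label{tone}
There is an absolute constant $C$ with the following property. For every $d\geq2$ there is $\kappa_d>0$, with
$$
\kappa_d<\frac2{d+1}\qquad\mbox{and}\qquad\kappa_d\leq\frac C{d^2},
$$
such that (\ref{main}) holds with $\kappa=\kappa_d$ for every well-distributed $A\subset\R^d$ and every $s\in(0,d)$.
\end{theorem}

\begin{theorem}\label{ttwo}
If $d\geq53$ and $A\subset\R^d$ is a Meyer set, then (\ref{main}) holds with $\kappa=0$.
\end{theorem}

\begin{corollary}\label{cor}
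With $\kappa$ as in either theorem, $\sigma_{\mu_s}(t)\lesssim t^{-\beta}$ for all $t\geq1$, where
$$
\beta=\min\Big\{s,\ s-1+(2-\kappa)\Big(1-\frac sd\Big)\Big\}.
$$
In particular, every well-distributed set has the optimal decay $t^{-s}$ for $s\leq d\,\frac{1-\kappa_d}{2-\kappa_d}=\frac d2-O(\frac1d)$.
\end{corollary}

One cannot take $\kappa_d$ arbitrarily small in every dimension.

\begin{theorem}\label{tthree}
Let $d=2$. There is an absolute $\varepsilon_0>0$ such that for every $s\in[1,2)$ there are a well-distributed set $A$ and a sequence $q\to\infty$ along which, for some $t\approx q^p$,
$$
\sigma_{\mu_s}(t)\gtrsim t^{-1}(t/q)^{\varepsilon_0}.
$$
For $s=1$ this reads $\sigma_{\mu_1}(t)\gtrsim t^{-1+\varepsilon_0/2}$, so the conjecture of \cite{IR} is false in the plane.
\end{theorem}

Thus in the plane the best exponent $\kappa$ lies strictly between $0$ and $2/3$. We do not determine it, and we do not settle the conjecture for general well-distributed sets when $d\geq3$.

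\section{Proofs of theorems}

We begin with a reduction common to the upper bounds. For a finite set $X\subset\R^d$, let $L(X)$ be the least constant in
$$
\int_{S^{d-1}}|\widehat a(\omega)|^2d\omega\leq L(X)\|a\|^2,\qquad\widehat a(\xi)=\sum_{x\in X}a_xe(-x\cdot\xi).
$$
By duality, $L$ is subadditive under unions. Since $\#A_q\approx q^d$,
\begin{equation}\label{red}
\sigma_{\mu_s}(t)\lesssim q^{-d}\,L\big((t/q)A_q\big)\,\eta(t/q^p).
\end{equation}
For $t\geq q$ the set $(t/q)A_q$ is a union of $O(1)$ sets that are $t/q$-separated. Hence (\ref{main}) follows from
\begin{equation}\label{goal}
L(X)\lesssim1+R\,\tau^{\kappa-2}\qquad\mbox{for $\tau$-separated }X\subset B(0,R),\quad\tau,R\geq1 .
\end{equation}
For Theorem \ref{ttwo} we need this only when $X\subset\tau A$.

Fix such an $X$. For dyadic $V\geq\tau/2$, let $\N(V)$ be the supremum of the norms of the matrices
\begin{equation}\label{mat}
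\Big(V^{-\frac{d-1}2}\chi\big(|x-y|/V\big)\,e(|x-y|)\Big)_{x\in X',\,y\in Y'} .
\end{equation}
Here $X',Y'\subset X$ have diameter at most $V/10$, and $\chi$ ranges over a fixed bounded family of smooth functions supported in $[1/2,2]$, specified by the next proof. We may assume that $V/4\leq|x-y|\leq3V$ on $X'\times Y'$, as otherwise the matrix vanishes. Put $n=V/\tau$. Since $\#X',\#Y'\lesssim n^d$,
\begin{equation}\label{triv}
\N(V)\lesssim V^{-\frac{d-1}2}n^d=V^{\frac{d+1}2}\tau^{-d}.
\end{equation}

\begin{lemma}\label{loc}
For every $T>0$,
$$
L(X)\lesssim\Big(1+\frac RT\Big)\Big(1+\sum_{\tau/2\leq V\leq2T}\N(V)\Big).
$$
\end{lemma}

\begin{proof}
This is the standard localization argument, as in \cite{AH}. By (\ref{triv}) the case $T<1$ follows from the case $T=1$. Enlarging $R$, we may therefore assume $1\leq T\leq R$.

Choose $\varphi$ with $|\varphi|\geq1$ on $B(0,1)$ and $\widehat\varphi$ smooth and supported in $B(0,1)$. Write $a_x=\varphi(x/R)a'_x$, so that $\|a'\|\leq\|a\|$ and $\widehat a=\widehat{a'}*R^d\widehat\varphi(R\,\cdot)$. By Cauchy--Schwarz,
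$$
\int_{S^{d-1}}|\widehat a|^2d\omega\lesssim R\int_{||\xi|-1|\leq1/R}|\widehat{a'}|^2d\xi .
$$
Let $\Phi$ be a radial test function supported in $B(0,1)$, with $\widehat\Phi\geq0$ everywhere and $\widehat\Phi\geq1$ on $B(0,2)$. The Fourier transform of $K_T(z)=\widehat{d\omega}(z)\Phi(z/T)$ is nonnegative, and it is $\gtrsim T$ where $||\xi|-1|\leq1/T$. Therefore
$$
L(X)\lesssim(R/T)\,\big\|(K_T(x-y))_{x,y\in X}\big\|.
$$
The diagonal contributes $O(1)$. For $|z|\geq1/4$ we have $\widehat{d\omega}(z)=|z|^{-(d-1)/2}\sum_\pm h_\pm(|z|)e(\pm|z|)$, with symbols $h_\pm$ of order zero. Decompose smoothly into the ranges $|z|\approx V$. For each $V$, partition $X$ by cubes of diameter $V/10$. Each cube interacts with $O(1)$ others, and each interaction is a sum of two matrices of the form (\ref{mat}) or their complex conjugates.
\end{proof}

With $T=\tau^{2d/(d+1)}$, Lemma \ref{loc} and (\ref{triv}) already give $\kappa=2/(d+1)$. To go further we need cancellation in (\ref{mat}).

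\subsubsection*{Proof of Theorem \ref{tone}: a power saving in every dimension}

The next estimate applies to measures that may be arbitrary below a scale much coarser than $\lambda^{-1/2}$. It would fail for the phase $x\cdot y$, as lattices show. The proof follows the outline of Vinogradov's method (Taylor expansion, H\"older's inequality, a mean value estimate) and uses the double large sieve of Bombieri and Iwaniec \cite{BI}.

\begin{proposition}\label{bil}
There is $\delta=\delta(d)>0$ such that the following holds. Let $\lambda\gtrsim1$. Let $\mu,\nu$ be finitely supported measures on $\R^d$ with $1/4\leq|x-y|\leq3$ on the product of their supports. Suppose that both give mass $O(\rho^d)$ to every ball of radius $\rho\geq\lambda^{-1/4}$. Then, whenever $|a|,|b|\leq1$,
$$
\Big|\iint a(x)b(y)e(\lambda|x-y|)\,d\mu(x)d\nu(y)\Big|\lesssim\lambda^{-\delta}.
$$
\end{proposition}

\begin{proof}
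We may assume that $\lambda$ is large.

{\sf Step 1.} We first study the Taylor coefficients in
$$
|e_1+u-v|=\sum_{\alpha,\beta}c_{\alpha\beta}u^\alpha v^\beta .
$$
For $W>0$ define
$$
g(W)=\max\Big(kW-\sum_{\alpha\in I}|\alpha|-\sum_{\beta\in J}|\beta|\Big).
$$
The maximum is over $k\geq0$ and $k$-element sets $I,J$ of nonzero multi-indices such that $\det(c_{\alpha\beta})_{I\times J}\neq0$. The empty determinant is $1$. If an index has order greater than $W$, expanding along its row or column gives a nonzero minor with a larger value. So only indices of order at most $W$ matter, and $g$ is finite and nondecreasing.

We claim that $g(W)\gtrsim W^3$ for large $W$. Up to nonzero row and column factors, $c_{\alpha\beta}$ is the derivative $\partial^{\alpha+\beta}$ of the Euclidean norm at $e_1$. On the plane of the first two coordinates, the norm is $z^{1/2}\bar z^{1/2}$. Write $[x]_k=x(x-1)\cdots(x-k+1)$. At $z=1$,
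$$
\partial_z^{i+i'}\partial_{\bar z}^{k+k'}|z|=[\tfrac12]_{i+i'}[\tfrac12]_{k+k'}.
$$
For $1\leq i,i',k,k'\leq j$ these numbers form the tensor square of the matrix
$$
[\tfrac12]_{i+i'}=[\tfrac12]_{i+1}\,[-\tfrac12-i]_{i'-1},
$$
which is nonsingular by Vandermonde's formula. Hence $(c_{\alpha\beta})_{1\leq|\alpha|,|\beta|\leq2j}$ has rank at least $j^2$, and $g(W)\geq j^2(W-4j)$. Taking $j=\lfloor W/6\rfloor$ proves the claim.

If $g(W)\leq2g(0.76W)$ held for all $W\geq100$, we would have $g(W)=o(W^3)$, because $2(0.76)^3<1$. So we may fix $U\geq100$ with
$$
\gamma:=g(U)-2g(0.76U)>0 .
$$

{\sf Step 2.} Put $r=\lambda^{-1/U}$ and $\rho_0=\lambda^{-0.24}$. Partition the supports by cubes of diameter $r/10$. It suffices to bound the contribution of each of the $O(r^{-2d})$ pairs of cubes by $r^{2d}\lambda^{-\delta}$.

Pick points $x_0,y_0$ of the supports in the two cubes, and write $x_0-y_0=\ell Oe_1$ with $O$ a rotation and $\ell\in[1/4,3]$. Substitute $x=x_0+\ell rOu$ and $y=y_0+\ell rOv$, and multiply both measures by $r^{-d}$. The resulting measures $\mu',\nu'$ live in the unit ball and give mass $O(\rho^d)$ to balls of radius $\rho\geq\rho_0$. The phase becomes $\lambda\ell\,|e_1+r(u-v)|$.

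Let $m=\lceil2U\rceil$. The Taylor terms with $|\alpha|>m$ or $|\beta|>m$ contribute $O(\lambda^{-1})$ to the phase. Those with $\alpha=0$ or $\beta=0$ can be absorbed into $a$ and $b$. We are left with an integral $\cal I$ whose phase is $F(u)\cdot MF(v)$, where
$$
F(u)=(u^\alpha)_{1\leq|\alpha|\leq m}\in\R^D,\qquad M=\big(\lambda\ell\,r^{|\alpha|+|\beta|}c_{\alpha\beta}\big)_{1\leq|\alpha|,|\beta|\leq m}.
$$
Let $s_j$ be the singular values of $M$, and put $\Pi(M)=\prod_j\max(1,s_j)$. This is comparable to the largest modulus of a minor of $M$, the empty minor included. Since $\lambda=r^{-U}$ and $\rho_0\lambda=r^{-0.76U}$,
\begin{equation}\label{pi}
\Pi(M)\approx r^{-g(U)},\qquad\Pi(\rho_0M)\approx r^{-g(0.76U)}.
\end{equation}
For ${\bf u}=(u_1,\dots,u_D)$ put $G({\bf u})=\sum_iF(u_i)$. H\"older's inequality with exponent $D$, applied once in each variable, gives
\begin{equation}\label{hol}
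|{\cal I}|^{D^2}\lesssim\Big|\iint a'({\bf u})b'({\bf v})\,e\big(G({\bf u})\cdot MG({\bf v})\big)\,d\mu'^{\otimes D}d\nu'^{\otimes D}\Big|
\end{equation}
for some $|a'|,|b'|\leq1$.

{\sf Step 3.} No nontrivial combination of the components of $F$ is constant, so the vectors $\partial_lF(u)$, for $u\in\R^d$ and $1\leq l\leq d$, span $\R^D$. Hence some $D\times D$ minor ${\cal J}({\bf u})$ of the differential of $G$ is a nonzero polynomial. Let $\epsilon=\max(r^{\gamma/4},\lambda^{-0.1})$, which is much larger than $\rho_0$.

The $\mu'^{\otimes D}$-measure of any set is at most a constant times the Lebesgue measure of its $\rho_0$-neighbourhood. The sublevel set estimate for polynomials therefore gives $\mu'^{\otimes D}\{|{\cal J}|<\epsilon\}\lesssim\epsilon^c$ for some $c>0$.

Let $P$ be the image under $G$ of the restriction of $\mu'^{\otimes D}$ to $\{|{\cal J}|\geq\epsilon\}$. We claim that
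\begin{equation}\label{ball}
P\big(B(\xi,\rho_0)\big)\lesssim\epsilon^{-1}\rho_0^D\qquad\mbox{for all }\xi\in\R^D .
\end{equation}
Indeed, the $\rho_0$-neighbourhood of the relevant set of ${\bf u}$ lies in a bounded part of $\{|{\cal J}|\geq\epsilon/2,\ |G-\xi|\lesssim\rho_0\}$. Fix the variables in which $\cal J$ does not differentiate. By B\'ezout's theorem, $G$ is $O(1)$-to-one in the other $D$ variables where ${\cal J}\neq0$. A change of variables and Fubini's theorem give (\ref{ball}). Define $P'$ in the same way from $\nu'$.

{\sf Step 4.} Rotate $P$ and $P'$ so that $M={\rm diag}(s_j)$. This preserves (\ref{ball}). For measures of bounded mass and bounded support, the double large sieve \cite[Lemma 2.4]{BI} gives, for $|a''|,|b''|\leq1$,
$$
\Big|\iint a''(\xi)b''(\zeta)e(\xi\cdot M\zeta)\,dP(\xi)dP'(\zeta)\Big|^2\lesssim\Pi(M)\,\sup_{\cal R}P({\cal R})\,\sup_{\cal R}P'({\cal R}),
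$$
where $\cal R$ runs over axis-parallel boxes with sides $\min(1,1/s_j)$. By (\ref{ball}), each supremum is
$$
\lesssim\epsilon^{-1}\prod_j\max\big(\rho_0,\min(1,1/s_j)\big)=\epsilon^{-1}\,\Pi(\rho_0M)/\Pi(M).
$$
Averaging $a'$ and $b'$ over the fibres of $G$ puts the main part of (\ref{hol}) in this form. With (\ref{pi}) we obtain
$$
|{\cal I}|^{D^2}\lesssim\epsilon^c+\epsilon^{-1}\Pi(\rho_0M)\,\Pi(M)^{-1/2}\lesssim\epsilon^c+\epsilon^{-1}r^{\gamma/2}.
$$
This is a negative power of $\lambda$.
\end{proof}

We return to (\ref{mat}), and assume as we may that $\delta<1$. Suppose $V\geq\tau^{4/3}$, so that $1/n\leq V^{-1/4}$. Proposition \ref{bil} then applies, with $\lambda=V$, to $n^{-d}$ times the counting measures on $X'/V$ and $Y'/V$. For the matrix ${\bf E}=(e(|x-y|))_{X'\times Y'}$ it gives
$$
\|{\bf E}\|^4\leq\sum_{x',y'}{\bf E}_{x'y'}\sum_{x,y}\overline{{\bf E}_{xy'}}\;\overline{{\bf E}_{x'y}}\;{\bf E}_{xy}\lesssim n^{4d}V^{-\delta}.
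$$
The factor $\chi(|x-y|/V)$ is an integral of characters of $x-y$ against a measure of bounded total variation, so it changes the norm by at most a constant factor. Hence
$$
\N(V)\lesssim V^{\frac{d+1}2-\frac\delta4}\tau^{-d}\qquad(V\geq\tau^{4/3}).
$$
The terms with $V\leq\tau^{4/3}$ sum to $O(1)$ by (\ref{triv}). Lemma \ref{loc} with $T=\tau^{2d/(d+1-\delta/2)}$ now proves (\ref{goal}) with
\begin{equation}\label{first}
\kappa=2-\frac{2d}{d+1-\delta/2}<\frac2{d+1}.
\end{equation}

\subsubsection*{Proof of Theorem \ref{tone}: high dimensions}

The argument has three steps. We write (\ref{mat}) as a superposition of Fourier matrices, show that few of them can be large on sets with small difference sets, and decompose an arbitrary set into such pieces. The middle step is an analogue, for approximate groups, of the gap principle of Bentkus and G\"otze \cite{BG} for theta sums.

\medskip
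{\sf Step 1.} Put $\Delta=\tau^2/V$, so that $V=n^2\Delta$, and suppose $\Delta\geq4$. The entries of (\ref{mat}) are $V^{-(d-1)/2}f(|x-y|^2/2)$, where
$$
f(Q)=\chi(\sqrt{2Q}/V)\,e(\sqrt{2Q}).
$$
On the support of $f$ the phase has first derivative in $[1/(2V),2/V]$ and second derivative of size $V^{-3}$. Van der Corput's lemma gives $|\widehat f|\lesssim V^{3/2}$. Integration by parts shows that the integral of $|\widehat f|$ outside $[1/(4V),4/V]$ is $O(V^{-N})$ for every $N$.

Apply Fourier inversion to $f$ and dilate by $1/\tau$. Since $V^{-(d-1)/2}V^{3/2}\tau^{-2}=\Delta^{-d/2}n^{2-d}$, we get
\begin{equation}\label{sup}
\N(V)\lesssim V^{-1}+\Delta^{-d/2}n^{2-d}\sup\int_{\Delta/4}^{4\Delta}\Big|\sum_{x,y}a_xb_y\,e\big(\theta|x-y|^2/2\big)\Big|\,d\theta .
\end{equation}
The supremum is over unit vectors $a,b$ supported on $X'/\tau$ and $Y'/\tau$. After a common translation these are $1$-separated subsets of $B(0,3n)$.

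\medskip
{\sf Step 2.} In the next two statements $n,\Delta\geq1$ are arbitrary, and $X,Y$ are $1$-separated subsets of $B(0,n)$. Let
$$
\F_\theta^{X,Y}=\big(e(\theta x\cdot y)\big)_{x\in X,\,y\in Y}.
$$
This matrix has the same norm as $(e(\theta|x-y|^2/2))$. Put $h=1/(\Delta n)$, and let $[x]$ be a nearest point to $x$ in $\frac h{2\sqrt d}\Z^d$. This rounding is injective on $1$-separated sets. Write ${\sf E}(Z)$ for the number of solutions of $z_1-z_2=z_3-z_4$ in $Z$.

We use two standard facts about a finite set $Z$ in an abelian group; see \cite[Chapters 2 and 6]{TV}.
\begin{itemize}
\item Pl\"unnecke--Ruzsa: if $\#(Z-Z)\leq K\#Z$, then $\#(Z+Z-Z)\leq K^3\#Z$.
\item Balog--Szemer\'edi--Gowers: if ${\sf E}(Z)\geq(\#Z)^3/K$, then some $Z'\subset Z$ has $\#Z'\geq(2K)^{-C}\#Z$ and $\#(Z'-Z')\leq(2K)^C\#Z$, with $C$ absolute.
\end{itemize}

\begin{lemma}\label{gap}
Let $K\geq1$ and $\Theta=\{\theta\in[\Delta,2\Delta]:\|\F_\theta^{X,Y}\|\geq n^d/K\}$.

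{\rm(i)} If $\Theta\neq\emptyset$, then ${\sf E}([X])\gtrsim\Delta^{-d}K^{-12}n^{3d}$.

{\rm(ii)} If $[X]-[X]$ and $[Y]-[Y]$ have at most $Kn^d$ elements each, then the Lebesgue measure of $\Theta$ satisfies $|\Theta|\lesssim\Delta^3K^{52/d}n^{-2}$.
\end{lemma}

\begin{proof}
Let $H_\theta(z)=|\sum_{x\in X}e(\theta x\cdot z)|^2$, so that $H_\theta\lesssim n^{2d}$. For $\theta\in\Theta$,
$$
n^{4d}K^{-4}\leq\|\F_\theta^{X,Y}\|^4\leq\sum_{y,y'\in Y}H_\theta(y-y').
$$
So there are $y_\theta\in Y$ and $Y_\theta\subset Y$ with
$$
\#Y_\theta\gtrsim n^dK^{-4},\qquad H_\theta(y-y_\theta)\gtrsim n^{2d}K^{-4}\quad(y\in Y_\theta).
$$
Also $\#X\gtrsim n^dK^{-2}$, because $\|\F_\theta^{X,Y}\|^2\leq\#X\,\#Y$.

Let $\widetilde H_\theta$ be the convolution of $H_\theta$ with $h^{-d}(1+|z|/h)^{-d-1}$. The exponential sum has spectrum in $B(0,2/h)$, so $H_\theta\lesssim\widetilde H_\theta$. The function $\widetilde H_\theta$ changes by at most a constant factor under translations of size $O(h)$. It is a sum of the characters $e(\theta(x_1-x_2)\cdot z)$, $x_1,x_2\in X$, with bounded coefficients.

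Let $\theta,\theta'\in\Theta$, and suppose that $[Y_\theta]$ and $[Y_{\theta'}]+v$ have $m$ common points. Then
$$
\widetilde H_\theta(z-y_\theta)\,\widetilde H_{\theta'}(z-v-y_{\theta'})\gtrsim n^{4d}K^{-8}
$$
on $m$ disjoint balls of radius $h/3$ in $B(0,2n)$. Integrate this product against $\psi(z/n)$, where $\psi\geq0$ is a Schwartz function with $\psi\geq1$ on $B(0,2)$ and $\widehat\psi$ supported in $B(0,1)$. The result is $\gtrsim mh^dn^{4d}K^{-8}$. Expanding in characters shows that it is $\lesssim n^d$ times the number of quadruples in $X$ with
\begin{equation}\label{quad}
|\theta(x_1-x_2)-\theta'(x_3-x_4)|\leq1/n .
\end{equation}
Thus (\ref{quad}) has $\gtrsim m\,\Delta^{-d}K^{-8}n^{2d}$ solutions.

For (i), take $\theta=\theta'$, $v=0$ and $m=\#Y_\theta$. On the solutions, $[x_1]-[x_2]-[x_3]+[x_4]$ takes $O(1)$ values. By Cauchy--Schwarz each value is taken at most ${\sf E}([X])$ times.

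For (ii), let $\theta\neq\theta'$ be in $\Theta$. Some $v$ gives
$$
m\geq\frac{\#Y_\theta\,\#Y_{\theta'}}{\#([Y]-[Y])}\gtrsim n^dK^{-9}.
$$
Fix a most popular pair $(x_2,x_4)$ in (\ref{quad}). Each $x_1$ then admits $O(1)$ values of $x_3$, so the values of $x_1$ that occur form a set $Z\subset X$ with
$$
\#Z\gtrsim\Delta^{-d}K^{-17}n^d .
$$
Put $\alpha=\theta/\theta'-1$. By (\ref{quad}), $\alpha x_1=x_3-x_1+w+O(h)$, with $w$ independent of $x_1$. Hence $X+\alpha Z$ lies within $O(h)$ of a translate of $[X]+[X]-[X]$. Since $\#([X]-[X])\lesssim K^3\#X$, the Pl\"unnecke--Ruzsa inequality shows that $X+\alpha Z$ is covered by $O(K^9\#X)$ balls of radius $h$.

On the other hand, some ball of radius $1/4$ contains a subset $Z'$ of $\alpha Z$ with $\#Z'\gtrsim\#Z/\max(1,|\alpha|n)^d$. The sets $x+Z'$, $x\in X$, are at mutual distances at least $1/2$, and each is $|\alpha|$-separated. So a ball of radius $h$ contains $O(\max(1,h/|\alpha|)^d)$ points of their union. Comparing the two counts and using $hn\leq1$, we find
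$$
\max\big(1,\,|\alpha|n,\,h/|\alpha|\big)\geq n/\Lambda,\qquad\mbox{where }\Lambda\approx\Delta K^{26/d}.
$$
If $n\leq\Lambda$, then (ii) follows from $|\Theta|\leq\Delta$. Otherwise any two elements of $\Theta$ satisfy
$$
|\theta-\theta'|\geq\Delta/\Lambda\qquad\mbox{or}\qquad|\theta-\theta'|\leq2\Lambda n^{-2}.
$$
Covering $[\Delta,2\Delta]$ by $O(\Lambda)$ intervals shorter than $\Delta/\Lambda$ gives $|\Theta|\lesssim\Lambda^2n^{-2}$.
\end{proof}

{\sf Step 3.} We now remove the hypothesis on the difference sets.

\begin{proposition}\label{lone}
There is an absolute constant $C_0$ such that, if $\Delta^d\lesssim n^4$, then
$$
\int_\Delta^{2\Delta}\Big|\sum_{x\in X,\,y\in Y}a_xb_y\,e\big(\theta|x-y|^2/2\big)\Big|\,d\theta\lesssim n^{d-2+C_0/d}\|a\|\,\|b\| .
$$
\end{proposition}

\begin{proof}
We may assume that $n$ is large in terms of $d$. Suppose that $X^*\subset X$ has $\|\F_\theta^{X^*,Y}\|\geq n^{d-4}$ for some $\theta\in[\Delta,2\Delta]$. Lemma \ref{gap}(i) gives ${\sf E}([X^*])\gtrsim n^{3d-52}$. By the Balog--Szemer\'edi--Gowers theorem, $X^*$ contains a set $X_i$ with
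\begin{equation}\label{piece}
\#X_i\geq n^{d-C_1},\qquad\#([X_i]-[X_i])\leq n^{d+C_1},
\end{equation}
where $C_1$ is absolute. Remove such sets for as long as possible. This partitions $X$ into sets $X_i$, $i\geq1$, satisfying (\ref{piece}), and a remainder $X_0$ with $\|\F_\theta^{X_0,Y}\|<n^{d-4}$ for all $\theta\in[\Delta,2\Delta]$. Partition $Y$ in the same way.

The terms involving $X_0$ or $Y_0$ contribute $O(\Delta n^{d-4}\|a\|\|b\|)$, which is acceptable because $\Delta\lesssim n^2$. For $i,j\geq1$, apply Lemma \ref{gap}(ii) to $X_i,Y_j$ with $K=n^{C_1+4}$. The norm of $\F_\theta^{X_i,Y_j}$ is always at most $(\#X_i\#Y_j)^{1/2}$, and off $\Theta$ it is at most $n^{-4}(\#X_i\#Y_j)^{1/2}$. Therefore
$$
\int_\Delta^{2\Delta}\|\F_\theta^{X_i,Y_j}\|\,d\theta\lesssim n^{-2+C_0/d}(\#X_i\#Y_j)^{1/2},\qquad C_0=12+52(C_1+4).
$$
Multiply by $\|a1_{X_i}\|\,\|b1_{Y_j}\|$ and sum. There is no loss from the number of pieces, since $\sum_i(\#X_i)^{1/2}\|a1_{X_i}\|\lesssim n^{d/2}\|a\|$ by Cauchy--Schwarz, and likewise for $b$.
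\end{proof}

Return to $n=V/\tau$ and $\Delta=\tau^2/V$. Let $d\geq3$, $\kappa=2C_0/d^2$ and $T=\tau^{2-\kappa}/8$. For $V\leq2T$ we have $\Delta\geq4\tau^\kappa$ and $n\leq\tau$. If $\Delta^d\leq n^4$, then (\ref{sup}) and Proposition \ref{lone}, applied on four dyadic intervals, give
$$
\N(V)\lesssim V^{-1}+\Delta^{-d/2}\tau^{C_0/d}=V^{-1}+(\tau^\kappa/\Delta)^{d/2}.
$$
If $\Delta^d>n^4$, then (\ref{triv}) gives $\N(V)\lesssim n\Delta^{-(d-1)/2}\leq\Delta^{-(d-2)/4}$. The sum in Lemma \ref{loc} is therefore $O(1)$, and (\ref{goal}) holds with $\kappa=2C_0/d^2$.

Let $\kappa_d$ be the smaller of this exponent and (\ref{first}) when $d\geq3$, and let $\kappa_2$ be given by (\ref{first}). This proves Theorem \ref{tone}.

\subsubsection*{Proof of Theorem \ref{ttwo}}

Let $X\subset\tau A$. Since $A-A$ is separated, the difference sets of $X'/\tau$ and $Y'/\tau$ have $O(n^d)$ elements. The same is true after translating and rounding, because each difference gives rise to $O(1)$ rounded differences. So Lemma \ref{gap}(ii) applies for every $K$ above a fixed constant. Decomposing according to the size of the norm, we get for $d\geq53$
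$$
\int_{\Delta/4}^{4\Delta}\|\F_\theta^{X'/\tau,\,Y'/\tau}\|\,d\theta\lesssim\Delta^3n^{d-2}\sum_{j\geq0}2^{-j(1-52/d)}\lesssim\Delta^3n^{d-2}.
$$
By (\ref{sup}), $\N(V)\lesssim V^{-1}+\Delta^{3-d/2}$ whenever $\Delta\geq4$. Lemma \ref{loc} with $T=\tau^2/8$ gives (\ref{goal}) with $\kappa=0$.

\subsubsection*{Proof of Theorem \ref{tthree}}

We use the arithmetic input from OpenAI's disproof of the unit distance conjecture, in the form given by Alon et al.\ \cite[Lemma 2.2 and the proof of Theorem 1.1]{AB}:
\begin{quote}
There are a positive integer $Q$ and CM fields ${\mathbb K}$ of arbitrarily large degree $2f$ such that $Q^{-1}{\cal O}_{\mathbb K}$ contains $2^f$ elements all of whose conjugates have modulus one.
\end{quote}
The averaging in Step 1 is also from \cite{AB}. Weights like the one in Step 2 appear in the counterexamples to the Mizohata--Takeuchi conjecture \cite{Ca,CZ,CF}. The last of these uses number fields to obtain a power loss for the sphere. Its weights are supported in boxes adapted to a small cap, whereas we need large values near every point of the plane.

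\medskip
{\sf Step 1.} Embed $Q^{-1}{\cal O}_{\mathbb K}$ as a lattice ${\cal L}\subset{\mathbb C}^f$. Taking norms shows that $\prod_j|\zeta_j|\geq Q^{-f}$ for every nonzero $\zeta\in{\cal L}$. Let $\Xi\subset{\cal L}$ consist of $N=2^f$ elements as above, and let ${\cal D}_B$ be the polydisc $\{\max_j|z_j|\leq B\}$.

Averaging over $y\in{\mathbb C}^f/{\cal L}$, we find $y$ such that $G={\cal L}\cap(y+{\cal D}_{40})$ is nonempty and a proportion at least $(39/40)^{2f}\geq N^{-0.1}$ of it lies in $y+{\cal D}_{39}$. Hence
\begin{equation}\label{unit}
\#\{(\zeta,\xi)\in G\times\Xi:\zeta+\xi\in G\}\geq N^{0.9}\,\#G .
\end{equation}
Identify ${\cal L}$ with a subgroup of $\R^2={\mathbb C}$ through the first coordinate. Then $\Xi\subset S^1$. The sets $G-G$, $G-G-\Xi$ and $\Xi-\Xi$ come from ${\cal D}_{81}$, so their nonzero elements have length at least $1/\tau_0$, where $\tau_0=(81Q)^f$.

\medskip
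{\sf Step 2.} Put
$$
u(x)=\sum_{\xi\in\Xi}e(-\xi\cdot x),\qquad w(x)=\frac1{\#G}\Big|\sum_{\zeta\in G}e(\zeta\cdot x)\Big|^2 .
$$
Fix a Schwartz function $\varphi\geq0$ with $\varphi(0)>0$, $\int\varphi=1$ and $\widehat\varphi$ supported in $B(0,1/2)$. Let $\varphi_z(x)=\tau_0^{-2}\varphi((x-z)/\tau_0)$. Only the zero frequency of $w$ or $wu$ survives integration against $\varphi_z$. So by (\ref{unit}), for every $z\in\R^2$,
$$
\int w\varphi_z=1,\qquad\int wu\,\varphi_z\geq N^{0.9}.
$$
The first identity shows that $w$ has bounded average on every disc of radius $\tau_0$. The region $|x-z|>N\tau_0$ therefore contributes $O(1/N)$ to the first integral and $O(1)$ to the second. It follows that, for large $f$, every disc of radius $N\tau_0$ contains a point where ${\rm Re}\,u\geq N^{0.9}/2$.

Set $\tau=4N\tau_0=4(162Q)^f$. For each $m\in\Z^2$ choose $a_m$ with
\begin{equation}\label{pts}
|a_m-m|\leq1/4,\qquad{\rm Re}\,u(\tau a_m)\geq N^{0.9}/2 .
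\end{equation}

{\sf Step 3.} Fix $c\in(0,1)$ with $|\widehat\phi|\geq1/2$ on $B(0,c)$. Define $q$ and $t$ by $t=\tau q=cq^p$. Since $p\leq2$, we have $q\geq\tau\geq N$.

Take a rapidly increasing sequence of degrees $f_k$, with corresponding parameters $q_k$. For each $m\in\Z^2$ use the point $a_m$ belonging to the least $k$ such that $|m|\leq q_k+1$. These points form a single well-distributed set $A$.

Fix a large $k$ and drop it from the notation. All but $O(q_{k-1}^2)$ points of $A_q$ satisfy (\ref{pts}) for this $k$, and we may assume that the exceptional proportion is $o(N^{-0.1})$. Put
$$
S(\omega)=\frac1{\#A_q}\sum_{a\in A_q}e(-\tau a\cdot\omega).
$$
Then $|\widehat{\mu_s}(t\omega)|\geq|S(\omega)|/2$ on $S^1$, and $\sum_{\xi\in\Xi}{\rm Re}\,S(\xi)\geq N^{0.9}/4$. As $|S|\leq1$, at least $N^{0.9}/8$ points of $\Xi$ have $|S(\xi)|\geq N^{-0.1}/8$.

The function $S$ is $2\pi t$-Lipschitz, and $\Xi$ is $1/\tau_0$-separated. So $|S|\gtrsim N^{-0.1}$ on $\gtrsim N^{0.9}$ disjoint arcs of length $\approx N^{-0.1}/t$, and
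$$
\sigma_{\mu_s}(t)\gtrsim N^{0.6}t^{-1}\approx t^{-1}\tau^{\varepsilon_0},\qquad\varepsilon_0=\frac{0.6\log2}{\log(162Q)} .
$$
Since $\tau=t/q$, this proves Theorem \ref{tthree}.

\section{Implications for decay rates and lattice point distributions}

\subsubsection*{Proof of Corollary \ref{cor}}

For $1\leq t\leq q$, the set $(t/q)A_q$ is a union of $O((q/t)^d)$ sets that are $1$-separated. So (\ref{red}) and Lemma \ref{loc} with $T=1$ give $\sigma_{\mu_s}(t)\lesssim t^{1-d}$. This suffices because $\beta\leq d-1$.

For $q\leq t\leq q^p$, substitute $q\geq t^{s/d}$ in the bound $q^{-d}+q^{2-d-\kappa}t^{\kappa-1}$ of (\ref{main}). For $t\geq q^p$ this expression is at most its value at $t=q^p$, and the decay of $\eta$ gives the claim.

No exponent $\beta>s$ is possible. It would make the $s'$-energy of $\mu_s$ bounded in $q$ for $s<s'<\min(\beta,d)$, whereas the individual bumps contribute $\gtrsim q^{ps'-d}$ to that energy.

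\subsubsection*{Lattice points on spheres}

Let $A=\Z^d$, and define $S$ and $t=\tau q=cq^p$ as in the last step of Section 2. Then $S(\omega)=1$ whenever $\tau\omega\in\Z^d$. If the sphere of radius $\tau$ carries $r(\tau)$ integer points, it follows that $\sigma_{\mu_s}(t)\gtrsim r(\tau)t^{1-d}$. This is the mechanism behind the lower bounds of \cite{IR}.

By pigeonholing, $r(\tau)\gtrsim\tau^{d-2}$ for arbitrarily large $\tau$, and then $\sigma_{\mu_s}(t)\gtrsim q^{2-d}t^{-1}$. So Theorem \ref{ttwo} is sharp for every $s\geq d/2$. For $s\geq d/2$ it also follows that the exponent of Corollary \ref{cor} for general sets is within $\kappa_d/2=O(d^{-2})$ of the best possible.

Conversely, (\ref{main}) implies $r(\tau)\lesssim\tau^{d-2+\kappa}$. For $\kappa=2/(d+1)$ the exponent is $d(d-1)/(d+1)$, which is the bound of Jarn\'\i k \cite{Ja} and Andrews \cite{An} for lattice points on strictly convex hypersurfaces. For lattices and spheres, exponential sum methods have long been known to do better. Theorem \ref{tone} shows that such an improvement persists for sets with no group structure. Likewise, Theorem \ref{ttwo} is a counterpart for Meyer sets of the bounds of Bentkus and G\"otze \cite{BG} and G\"otze \cite{Go} for lattice points in thin ellipsoidal shells.

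\subsubsection*{The conjecture in higher dimensions}

The construction in Theorem \ref{tthree} works because in the plane any positive power of $\tau$ exceeds the lattice count $\tau^{d-2}$. It does not give a counterexample when $d\geq3$. On the positive side, the proof of Proposition \ref{lone} treats each pair of pieces separately and discards the phases $e(\theta|x|^2/2)$. We expect that removing the loss $n^{C_0/d}$ would require using them. This leaves the following form of the conjecture of \cite{IR}.

\begin{question}
Does (\ref{goal}) hold with every $\kappa>0$ when $d\geq3$, or at least when $d$ is sufficiently large?
\end{question}

\end{document}
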